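\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\d}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Exceptional domains and minimal bigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We consider planar domains carrying a positive harmonic function
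  with zero Dirichlet data and constant Neumann data.
  Those with finitely many boundary components, or finitely many
  per period, were classified by Traizet.
  Here we remove all assumptions on topology and symmetry:
  such a domain is a half-plane, the exterior of a disk,
  the hairpin domain of Hauswirth, H\'elein and Pacard,
  or one of the periodic domains of Baker, Saffman and Sheffield.
  It follows that the catenoid and Scherk's singly periodic surfaces
  are the only minimal bigraphs in three-space.
\end{abstract}
\maketitle

\section*{Introduction}

Harmonic functions whose gradient has constant length along a free
boundary first arose in the theory of jets and hollow vortices.
They are the solutions of the one-phase Bernoulli problem,
and the entire solutions serve as local models for free boundaries
close to a singularity~\cite{jk}.
Hauswirth, H\'elein and Pacard~\cite{hhp} found a new entire solution
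in the plane and raised the problem of classifying all of them.
Khavinson, Lundberg and Teodorescu~\cite{klt} treated the simply
connected case under a regularity assumption at infinity.
Traizet~\cite{tr} then discovered a correspondence with minimal surfaces
and used it to settle the case of finite connectivity and its periodic
analogue. Related results were obtained by Eremenko and Lundberg~\cite{el}.
To our knowledge, the general case of infinitely many boundary
components has remained open.

We approach it with the conjugate surface method, in the form used by
Gro{\ss}e-Brauckmann, Kusner and Sullivan~\cite{gks} to classify coplanar
surfaces of constant mean curvature.
They cut a surface along its mirror plane, conjugate the upper half,
and project the conjugate to the two-sphere.
Each mirror curve collapses to a point, and the analysis takes place
on the resulting surface of constant curvature with marked points.
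For minimal surfaces the projection is to a flat plane,
as in the work of Cos\'{\i}n and Ros~\cite{cr}.
We will see that this collapse remains useful when there are infinitely
many mirror curves, about whose sizes and positions nothing is known.

We begin with the definitions.
A \emph{smooth domain} is a connected open set $\Omega\subsetneq\C$
which is bounded by a smooth, properly embedded curve (usually
disconnected) and lies locally on one side of it.
The components of $\C\smallsetminus\Omega$ are its \emph{holes};
they may be unbounded.

\begin{definition}
  A smooth domain $\Omega$ is \emph{exceptional} if there is a function
  $u\in C^\infty(\overline\Omega)$ with
  $$
    \Delta u=0,\quad u>0 \quad\text{in }\Omega,\qquad\qquad
    u=0,\quad |\nabla u|=1 \quad\text{on }\d\Omega .
  $$
  We extend $u$ by zero to the holes and put $g:=2u_z$,
  so that $\nabla u=\bar g$.
\end{definition}

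The half-plane and the exterior of the unit disk are exceptional,
and so is the \emph{hairpin} $\{|\Re z|<\pi/2+\cosh\Im z\}$ of~\cite{hhp}.
Baker, Saffman and Sheffield~\cite{bss} found a family~$\Omega_a$,
$0<a<1$, whose holes form a periodic row of convex ovals (see also~\cite{tr}).
On~$\Omega_a$ the function~$g$ takes all values in the unit disk
except~$\pm a$, and
\begin{equation}\label{eq:model}
  g_z=(a^2-g^2)(1-a^2g^2),\qquad
  u=\frac1{2(1-a^4)}\,\log\left|\frac{1-a^2g^2}{g^2-a^2}\right| .
\end{equation}
For $a=0$ these formulas describe the exterior~$\Omega_0$ of the unit disk.

\begin{theorem}[\cite{tr}]\label{th:traizet}
  An exceptional domain with finitely many boundary components is similar
  to the half-plane, the exterior of the disk, or the hairpin.
\end{theorem}

Traizet also showed that the~$\Omega_a$ are the only further examples
which are invariant under a translation and have finitely many boundary
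components in the quotient.
Our main theorem says that the list is complete without any hypothesis:

\begin{maintheorem}
  Every exceptional domain in the plane is similar to the half-plane,
  the hairpin, or one of the domains~$\Omega_a$ with $0\le a<1$.
\end{maintheorem}

A \emph{minimal bigraph} is a smooth connected minimal surface in~$\R^3$
consisting of the points $(X,\pm H(X))$, where $X$ ranges over the closure
of a smooth domain, and $H$ is continuous, positive inside and zero on
the boundary. Traizet's correspondence gives the following consequence.

\begin{maincorollary}
  A minimal bigraph is a catenoid or one of Scherk's singly periodic surfaces.
\end{maincorollary}

The corollary bears on the conjecture of Meeks that these are the only
connected minimal surfaces with the area growth of two planes.
That conjecture is known for finite total curvature by Schoen's
theorem~\cite{sch}, and for surfaces with an infinite symmetry group by the
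work of Meeks and Wolf~\cite{mw}.
In both cases Alexandrov reflection first shows that the surface is a bigraph.
Our result needs neither finiteness nor periodicity, and its proof does not
use~\cite{mw}. It does not settle the full conjecture, since we do not
produce the mirror plane.

Several other ideas in the proof have earlier sources.
Mazet and Traizet~\cite{mt} described mirror curves as point singularities
of a maximal graph, and Cheng and Yau~\cite{cy} used the Lorentzian distance
to exhaust such graphs.
Comparing a solution at each point with an osculating member of a known
family is the method of G\'alvez and Mira~\cite{gm}.
Shiffman~\cite{shi} brought the four-vertex theorem to minimal surfaces.
Our cutoff functions are constant on holes, as in Schramm's
transboundary extremal length~\cite{schramm}.

The paper is organized as follows.
In Section~1 we construct the conjugate projection $x\colon\C\to\C$,
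which collapses each hole to a point.
We show that it is proper unless Theorem~\ref{th:traizet} applies.

In Section~2 we study the maximal graph over the image of~$x$.
A monotonicity formula shows that it has quadratic area growth and is
asymptotically flat. This supplies our cutoff functions.

In Section~3 we define the \emph{osculating map}~$b$ from~$\overline\Omega$
to the unit disk, which equals~$a^2$ on~$\Omega_a$.
Its Jacobian is nonnegative, while the four-vertex theorem shows that
its boundary values have nonpositive winding number.

In Section~4 we combine these facts in a Liouville theorem,
showing that $b$ is constant, and deduce the Main Theorem.

\section{The conjugate projection}

From now on $\Omega$ is an exceptional domain other than a half-plane.
Locally $u=\Re w$, where $dw=g\,dz$.
Where $g\ne0$ we write~$\d_u$ for the derivative along the gradient lines
of~$u$, parametrized by~$u$.
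Near a boundary point, $\zeta:=iw=t+iu$ is a conformal coordinate,
and $t$ is arclength along~$\d\Omega$, oriented with $\Omega$ on the left.
Since $|g|=1$ on~$\d\Omega$, the function~$g$ extends holomorphically
across the boundary by reflection in this coordinate.

\subsection{Gradient and curvature bounds}

The first lemma is known (compare \cite{el,tr}); we include the short proof.

\begin{lemma}\label{le:grad}
  We have $|g|<1$ in~$\Omega$.
  Each hole is convex, and its boundary has curvature $\kappa>0$.
\end{lemma}
\begin{proof}
  Let $z\in\Omega$ have distance~$\delta$ from~$\d\Omega$.
  Harnack's inequality and a logarithmic barrier show that
  $|\nabla u|\ge c\,u(z)/\delta$ at a nearest boundary point.
  Thus $u(z)\le C\delta$, and so $g$ is bounded.
  Extended by zero, $\log^+|g|$ is a bounded subharmonic function on~$\C$,
  hence vanishes.
  As $\Omega$ is not a half-plane, $g$ is not constant, so $|g|<1$.
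  Finally, $\kappa=-\d_u\log|g|$ on~$\d\Omega$,
  and this is positive by the Hopf lemma.
\end{proof}

In particular, $u\le\dist(\cdot,\d\Omega)$ in~$\Omega$.
We regard $G:=g^2$ as a map to the Poincar\'e disk of curvature~$-1$, and put
$$
  \nu:=\frac{1-|g|^2}{1+|g|^2},\qquad\qquad
  p:=\frac{4u\,|g_z|}{1-|g|^4}.
$$
The hyperbolic distance from~$0$ to~$G$ is $-\log\nu$.
Since $\d_uG=2g_z$, the hyperbolic speed of~$G$ along a gradient line
is~$p/u$. Hence
\begin{equation}\label{eq:gamma}
  u\,\d_u\log\nu=p\cos\gamma,
\end{equation}
where $\gamma\in[0,\pi]$ is the angle at~$G$ between $\d_uG$ and
the direction toward~$0$.

Near a boundary point we compose~$G$ with a M\"obius transformation
to the upper half-plane, obtaining a holomorphic function $F(\zeta)$.
It is real on~$\d\Omega$, where $F_\zeta>0$, and
\begin{equation}\label{eq:pF}
  p=\frac{u\,|F_\zeta|}{\Im F}=1-\tfrac13\,\mathcal S F(t)\,u^2+O(u^4).
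\end{equation}
Here $\mathcal SF=F'''/F'-\tfrac32(F''/F')^2$ is the Schwarzian derivative.
Note that $p$ is real-analytic in $(t,u)$ and even in~$u$.
The next lemma is a version of the Schwarz--Ahlfors lemma.

\begin{lemma}\label{le:p}
  We have $p\le1$. If some hole is bounded, then $p<1$ in~$\Omega$
  and $\mathcal SF>0$ on~$\d\Omega$.
\end{lemma}
\begin{proof}
  The Schwarz--Pick lemma on the disk of radius~$u(z)$ about~$z$ gives $p\le4$.
  Away from the zeros of~$g_z$ we compute
  \begin{equation}\label{eq:lapp}
    \Delta\log p=\frac{|g|^2}{u^2}\,(p^2-1).
  \end{equation}
  Since $p=1$ on~$\d\Omega$, the function $\log^+p$, extended by zero,
  is bounded and subharmonic on~$\C$. Thus $p\le1$.

  If $p=1$ at an interior point, then $p\equiv1$ by the strong maximum principle.
  By~\eqref{eq:pF}, $G$ is then a M\"obius function of~$t$ along each boundary curve.
  Such a function is not periodic, so no hole is bounded.

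  Now suppose $p<1$. Near the boundary put $\phi:=-u^{-2}\log p$,
  a smooth function which is even in~$u$.
  From~\eqref{eq:lapp} and $1-p^2\le-2\log p$ we get
  $\phi_{tt}+\phi_{uu}+4\phi_u/u\le0$.
  That is, $\phi(t,|y|)$ is superharmonic on an open subset of $\R\times\R^5$.
  It is positive for $y\ne0$, hence also for $y=0$,
  where it equals $\mathcal SF/3$.
\end{proof}

\subsection{Collapsing the holes}

Consider the one-form
$$
  dx:=\tfrac12\big(dz+\bar g^{\,2}\,d\bar z\big).
$$
It is closed in~$\Omega$ and vanishes on vectors tangent to~$\d\Omega$.
Its extension by zero is therefore closed on~$\C$, and defines a
Lipschitz map $x\colon\C\to\C$, the \emph{conjugate projection}.
It is constant on each hole~$K$, with a value we call~$x_K$.

In~$\Omega$ the derivative of~$x$ is symmetric, with eigenvalue
$(1+|g|^2)/2$ in the direction of~$\nabla u$ and eigenvalue
$$
  \mu:=\tfrac12\big(1-|g|^2\big)>0
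$$
in the perpendicular direction.
So $x=\nabla\psi$ for a convex function~$\psi$.
The fibers of~$x$ are convex sets, so they are exactly the holes and
the single points of~$\Omega$.

We recall some standard properties of gradients of convex functions.
The interior~$\D$ of $x(\C)$ is convex, and $x(\C)\subset\overline\D$.
Compact subsets of~$\D$ have compact preimages.
In particular, the points~$x_K$ do not accumulate in~$\D$,
and $u=h\circ x$ for a continuous function~$h$ on~$\D$.
Away from the points~$x_K$ we have $|\nabla h|=2|g|/(1+|g|^2)<1$.
Thus $h$ is $1$-Lipschitz and extends to~$\overline\D$,
with $u=h\circ x$ on all of~$\C$.

\begin{definition}
  A \emph{null ray} is a pair $(x_0,n)$, with $n$ a unit vector,
  such that $x_0+sn\in\overline\D$ and $h(x_0+sn)=s$ for all $s\ge0$.
\end{definition}

\begin{lemma}\label{le:null}
  {\rm(i)} If $z_j\in\d\Omega$ satisfy $\kappa(z_j)\to0$, $x(z_j)\to x_0$
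  and $\nabla u(z_j)\to n$, then $(x_0,n)$ is a null ray.

  {\rm(ii)} If $(x_0,n)$ is a null ray, then $(x_K-x_0)\cdot n\le0$
  for every hole~$K$. The inequality is strict if $n$ is an outward
  normal of~$K$ at some point, and in particular if $K$ is bounded.
\end{lemma}
\begin{proof}
  (i) Follow the gradient line of~$u$ from~$z_j$.
  By~\eqref{eq:gamma} and Lemma~\ref{le:p}, the ratio $\nu/u$ is nonincreasing
  along it, and its initial value is $\kappa(z_j)$.
  Thus $\nu\le\kappa(z_j)u$, so the line meets no zero of~$g$ while
  $\kappa(z_j)u<1$. Moreover $|g_z|\le\nu/u\le\kappa(z_j)$ along it.
  For bounded~$u$ it follows that $\nabla u\to n$ and $\d_ux\to n$ uniformly.
  This gives the claim.

  (ii) For $y\in\overline\D$ we have $h(y)\ge s-|y-x_0-sn|$.
  Letting $s\to\infty$, we see that the harmonic function
  $v:=u-(x-x_0)\cdot n$ is nonnegative on~$\overline\Omega$.
  On~$\d K$ it equals $-(x_K-x_0)\cdot n$.
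  It does not vanish identically, since $|\nabla h|<1$.
  At a boundary point where $\nabla u=n$ its normal derivative is zero,
  so by the Hopf lemma $v$ is positive there.
\end{proof}

\subsection{Properness}

\begin{proposition}\label{pr:proper}
  Either $\Omega$ has at most two holes, or all holes are bounded
  and $x$ is proper.
\end{proposition}
\begin{proof}
  Suppose first that some hole~$K$ is unbounded.
  Its outward normals fill an open arc of length at most~$\pi$,
  with endpoints $n_1,n_2$.
  Since $\int_{\d K}\kappa<\infty$, Lemma~\ref{le:null}(i) shows that
  $(x_K,n_1)$ and $(x_K,n_2)$ are null rays.
  The convex function $\psi(z)-x_K\cdot z$ is constant on~$K$,
  hence nonincreasing in the direction of any ray contained in~$K$.
  Thus $x-x_K$ always lies in the closed convex cone generated by the arc.

  For any other hole~$K'$, the nonzero vector $x_{K'}-x_K$ lies in this cone
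  and has nonpositive product with $n_1$ and~$n_2$.
  So the arc is a semicircle, and $x_{K'}-x_K$ points toward its midpoint.
  By Lemma~\ref{le:null}(ii), $K'$ is unbounded.
  We have shown that all holes are unbounded, and that the points~$x_K$
  lie on a line, none of them between two others.
  Hence there are at most two holes.

  Now let all holes be bounded. By Lemma~\ref{le:null}(ii), the directions
  of the null rays from a given point cannot contain~$0$ in their convex hull.

  We claim that holes~$K_j$ with $x_{K_j}\to x_0$ have bounded perimeter.
  Otherwise, pass to a subsequence whose perimeters diverge, and push normalized
  arclength on~$\d K_j$ forward to the unit circle by the outward normal.
  These probability measures have barycenter~$0$, and so does a
  subsequential limit.
  Since $\d K_j$ has total curvature~$2\pi$, each~$n$ in the support of
  the limit is a limit of normals at points where $\kappa\to0$.
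  So each such $(x_0,n)$ is a null ray, a contradiction.

  It remains to show $\D=\C$.
  If not, choose $x_\infty\in\d\D$ with outward unit normal~$e$,
  and points~$z_j$ with $x(z_j)\to x_\infty$.
  A subsequence of the translates $x_j:=x(z_j+\cdot)$ converges
  locally uniformly to the gradient of a convex function~$\psi_\infty$.
  The derivative $\d_e\psi_\infty$ is maximal at~$0$,
  so $\nabla\psi_\infty=x_\infty$ along the ray~$\R_+e$.
  Replacing $z_j$ by $z_j+t_je$, with $t_j\to\infty$ slowly, we may assume this
  holds on the whole line~$\R e$.
  By convexity, $\nabla\psi_\infty$ is then constant on all parallel lines.
  Thus the nonnegative functions
  \begin{equation}\label{eq:ee}
    \d_e(x_j\cdot e)=\tfrac12\big(1+\Re(g_j^2e^2)\big)\,1_{\Omega-z_j}
  \end{equation}
  tend to zero in $L^1_{\rm loc}$, where $g_j:=g(z_j+\cdot)$.
  The functions $u_j:=h\circ x_j$ converge to a limit~$u_\infty$,
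  smoothly on $\{u_\infty>0\}$.
  By~\eqref{eq:ee} we have $\nabla u_\infty=\pm ie$ on each component of this set,
  so each component is a half-plane bounded by a line parallel to~$e$.

  If there are two such half-planes with a common boundary, they give two null
  rays from the same point with opposite directions. This is impossible.
  Otherwise $u_\infty$ vanishes on an open strip parallel to~$e$.
  The distribution $\Delta u_j$ is arclength on $\d\Omega-z_j$,
  and $\Delta(u_j^2)=2|\nabla u_j|^2$.
  So on compact subsets of the strip, both the length of $\d\Omega-z_j$ and
  $\int|\nabla u_j|^2$ tend to zero.
  By~\eqref{eq:ee}, the area of $\Omega-z_j$ there tends to zero as well.
  Hence the strip contains longer and longer segments parallel to~$e$,
  each within a single translated hole, on which $x_j$ stays bounded.
  This contradicts the claim.
\end{proof}

In Sections~2, 3 and~4.1 we assume that all holes are bounded and that
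$x$ is proper.

\section{The conjugate surface at infinity}

The graph of~$h$ is a maximal surface in Minkowski space, with a singular
point for each hole. We parametrize it by
$$
  f:=(x,u)\colon\overline\Omega\to\R^{2,1}.
$$
This map is harmonic, and it induces the metric $|dx|^2-du^2=\mu^2|dz|^2$.
Until the end of Section~4.1, norms of one-forms, gradients and the area
element~$dA$ refer to this metric, unless we say otherwise.
The future unit normal is
$$
  N=\frac{(2\bar g,\;1+|g|^2)}{1-|g|^2},
$$
with third component $N_3=1/\nu$.
The shape operator~$S$, defined by $dN=S\,df$, has eigenvalues
$\pm4|g_z|/(1-|g|^2)^2$. These equal $\pm p/\ell$, where
$$
  \ell:=u\nu .
$$

\subsection{The foot of the normal}

The normal line at~$f$ meets the horizontal plane in a point~$\xi$, given by
$$
  f=(\xi,0)+\ell N,\qquad\text{that is,}\qquad
  \xi=x-\frac{2u\bar g}{1+|g|^2}.
$$
Both $\xi$ and~$\ell$ are smooth on~$\overline\Omega$.
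On the boundary of a hole~$K$ we have $\xi=x_K$ and $\ell=0$.

\begin{lemma}\label{le:foot}
  For each unit tangent vector~$X$ we have $|d\xi(X)|^2+d\ell(X)^2\le4$.
  Moreover, where $g\,g_z\ne0$,
  $$
    |d\xi(X)|\le2\nu+(1-p)+\gamma .
  $$
\end{lemma}
\begin{proof}
  Differentiating gives $(d\xi(X),0)+d\ell(X)N=V$,
  where $V:=(I-\ell S)X$ is tangent and $|V|\le1+p\le2$.
  Therefore $|d\xi(X)|^2=|V|^2-d\ell(X)^2$, which proves the first claim.

  Choose an orthonormal tangent frame with $a_1$ in the direction of
  increasing~$u$ and $a_2$ horizontal.
  The third component of~$a_1$ is $\sqrt{1-\nu^2}/\nu$.
  Comparing third components gives
  $d\ell(X)=\sqrt{1-\nu^2}\,\langle V,a_1\rangle$, so
  $$
    |d\xi(X)|^2=\nu^2\langle V,a_1\rangle^2+\langle V,a_2\rangle^2 .
  $$
  Next, $\langle Sa_1,a_1\rangle=\d_uN_3$.
  Since $S$ is traceless, \eqref{eq:gamma} yields
  $\ell\langle Sa_2,a_2\rangle=p\cos\gamma$. Thus
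  $$
    |\langle V,a_2\rangle|\le|(I-\ell S)a_2|=|1-pe^{i\gamma}|\le(1-p)+\gamma .
    \qedhere
  $$
\end{proof}

\subsection{A monotonicity formula}

We normalize~$x$ to vanish on one hole, and put
$$
  q:=\langle f,f\rangle=|x|^2-u^2,\qquad
  s:=\langle f,N\rangle,\qquad
  r^2:=|\xi|^2+\ell^2 .
$$
Expanding $f=(\xi,0)+\ell N$ gives
\begin{equation}\label{eq:qr}
  q=r^2+2\ell s .
\end{equation}
The tangential part of~$f$ has length $m:=\sqrt{q+s^2}$.
With $\Delta_f$ denoting the Laplacian of the induced metric, we have
the standard formulas
\begin{equation}\label{eq:std}
  |\nabla q|=2m,\qquad \Delta_fq=4,\qquad
  |\nabla s|=\frac{pm}{\ell},\qquad \Delta_fs=\frac{2p^2}{\ell^2}\,s .
\end{equation}

Since $|\nabla h|<1$ off a discrete set, there is $\delta>0$ with
$h\le1-\delta$ on the unit circle.
Then $h\le|x|-\delta$ and $q\ge\delta|x|$ for $|x|\ge1$.
So $q$ is a proper nonnegative function on~$\overline\Omega$.

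\begin{lemma}\label{le:mono}
  Let $A(Q)$ be the area of $\{q\le Q\}$. For $Q>1$ we have
  $$
    \frac{A(Q)}Q+\int_{\{1<q<Q\}}\frac{s^2}{q^2}\,dA=A(1).
  $$
\end{lemma}
\begin{proof}
  On the boundary of a hole~$K$, the function~$q$ is constant, and its
  Euclidean normal derivative is $2x_K\cdot n$, where $n$ is the unit normal.
  This integrates to zero, because $\d K$ is closed.
  So for a Lipschitz function~$\phi$ vanishing near infinity, Green's formula
  has no boundary terms, and \eqref{eq:std} gives
  $$
    \int_\Omega\big(\phi'(q)(q+s^2)+\phi(q)\big)\,dA=0 .
  $$
  Take $\phi(q)=1/q-1/Q$ on $[1,Q]$, extended as a constant on either side.
\end{proof}

\begin{proposition}\label{pr:inf}
  The function~$r$ is proper on~$\overline\Omega$, and for large~$R$
  the set $\{r\le R\}$ has area at most~$CR^2$.
  Moreover, $p\to0$ as $z\to\infty$ within $\{\ell\ge r/3\}$.
\end{proposition}
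\begin{proof}
  For $z\in\Omega$ let $D(z)$ be the Euclidean disk of radius $u(z)/2$ about~$z$.
  By the Schwarz--Pick lemma, each of $u$, $\mu$ and~$\ell$ is comparable
  on~$D(z)$ to its value at~$z$, with universal constants.
  The induced metric there is comparable to $(\ell(z)/u(z))^2|dz|^2$.
  Since $u(z)\le|z|+C$, these disks leave every compact set as $z\to\infty$.

  We claim that $\sigma:=\ell s/q$ tends to zero at infinity.
  From $\ell^2\le r^2=q(1-2\sigma)$ we get $\ell m/q\le1-\sigma$.
  Then \eqref{eq:std} and $|\nabla\ell|\le2$ give
  $$
    \ell\,|\nabla\sigma|\le2|\sigma|+(1+2|\sigma|)\,\frac{\ell m}q\le8
    \qquad\text{wherever }|\sigma|\le1 .
  $$
  Suppose $|\sigma(z)|\ge\epsilon$, where $0<\epsilon<1$.
  Then $|\sigma|\ge\epsilon/2$ on a disk about~$z$ of Euclidean radius
  $c\,\epsilon u(z)$.
  The integral of $s^2/q^2=\sigma^2/\ell^2$ over this disk
  is at least $c'\epsilon^4$.
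  By Lemma~\ref{le:mono} this is impossible for large~$|z|$, proving the claim.

  Now \eqref{eq:qr} shows $r^2/q\to1$.
  So $r$ is proper, and the area bound follows from Lemma~\ref{le:mono}.

  Finally, let $z\to\infty$ with $\ell(z)\ge r(z)/3$.
  By Lemma~\ref{le:foot} we have $r\le C\ell(z)$ on~$D(z)$,
  so $|s|=|\sigma|q/\ell=o(\ell(z))$ there.
  In Euclidean terms the last equation of~\eqref{eq:std} reads
  $\Delta s=2(p\mu/\ell)^2s$, and $\mu/\ell\le1/u$.
  The interior gradient estimate on~$D(z)$ therefore gives
  $$
    p\,m=\ell\,|\nabla s|\le C\sup_{D(z)}|s|=o(\ell)\qquad\text{at }z .
  $$
  Since $m\ge\sqrt q\ge\ell/2$ for large~$|z|$, we conclude $p(z)\to0$.
\end{proof}

\section{The osculating map}

In the examples~\eqref{eq:model} there are constants $b$ and $\lambda>0$ with
$$
  \frac{G-b}{1-\bar bG}=\text{const}\cdot e^{-\lambda w},
$$
where the constant has modulus one.
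So along a gradient line, $G$ moves straight toward~$b$.
Writing $U=\lambda u$, its distance~$d$ from~$b$ satisfies
$\tanh(d/2)=e^{-U}$, and its hyperbolic speed is $\lambda/\sinh U$.
We turn these relations into a definition for an arbitrary domain.

\subsection{The differential of the osculating map}

\begin{definition}
  At a point of~$\Omega$ where $g_z\ne0$, we have $0<p<1$
  by Lemma~\ref{le:p}. Define positive numbers $U$, $\lambda$ and~$d$ by
  $$
    p=\frac U{\sinh U},\qquad \lambda=\frac Uu,\qquad \tanh\frac d2=e^{-U}.
  $$
  The \emph{osculating map}~$b$ assigns to this point the point at hyperbolic
  distance~$d$ from~$G$ in the direction~$g_z$.
  At the zeros of~$g_z$ we set $b:=G$.
\end{definition}

Explicitly,
$$
  b=\frac{G+v}{1+\bar Gv},\qquad\text{where}\qquad
  v=\frac{2u\,g_z}{1-|g|^4}\cdot\frac{1-e^{-2U}}U .
$$
Near a zero~$z_0$ of~$g_z$ we have $U\to\infty$, while the Euclidean gradient
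of~$U$ is $O(1/|z-z_0|)$.
So $b$ is locally Lipschitz in~$\Omega$, and smooth off a discrete set.

Let $E_1$ be the hyperbolic unit vector at~$b$ pointing away from~$G$,
and let $E_2$ be its rotation by~$\pi/2$.
We write $*$ for the Hodge star, with $*du=\Im dw$, and put
$$
  \L:=\coth U-1/U\in(0,1).
$$

\begin{proposition}\label{pr:db}
  Where $g\,g_z\ne0$, the one-form $\alpha:=-u\,d\lambda$ satisfies
  $$
    db=\frac1{\sinh U}\big(\alpha\,E_1+\L\,{*\alpha}\,E_2\big).
  $$
  In particular, the Jacobian of~$b$ is nonnegative, and it vanishes
  only where $db$ and~$d\lambda$ do.
\end{proposition}
\begin{proof}
  The metric $|dw|^2/u^2$ has the orthonormal coframe
  $\omega_1=du/u$, $\omega_2=*\omega_1$, with connection form
  $\omega_{12}=-\omega_2$.
  Let $e_1,e_2$ be the positive orthonormal frame along~$G$ with $e_1$
  in the direction of~$\d_uG$.
  Then $dG=p\,(\omega_1e_1+\omega_2e_2)$.
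  Since $d\log p=-\L\,dU$, this frame has the connection form
  $$
    \theta_{12}=\omega_{12}+*d\log p=-\omega_2-\L\,{*dU}.
  $$
  In the hyperboloid model, $b=\cosh(d)\,G+\sinh(d)\,e_1$.
  We have $\sinh d=1/\sinh U$ and $\cosh d=\coth U$,
  and the differential of the function~$d$ is $-dU/\sinh U$. Hence
  \begin{align*}
    db&=\Big(p\,\omega_1-\frac{dU}{\sinh U}\Big)E_1
       +\Big(p\coth U\,\omega_2+\frac{\theta_{12}}{\sinh U}\Big)E_2\\
      &=\frac{U\omega_1-dU}{\sinh U}\,E_1
       +\L\,\frac{U\omega_2-*dU}{\sinh U}\,E_2 .
  \end{align*}
  It remains to note that $U\omega_1-dU=-u\,d\lambda$.
\end{proof}

\subsection{Boundary values}

On~$\d\Omega$ write $G=e^{i\Theta}$. Then $k:=d\Theta/dt$ is positive,
and we can regard it locally as a function of~$\Theta$.

\begin{lemma}\label{le:bdry}
  The functions $\lambda$ and~$b$ extend smoothly to~$\d\Omega$,
  with $\lambda>0$ and $|b|<1$. There they satisfy
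  \begin{equation}\label{eq:caustic}
    k_{\Theta\Theta}-ik_\Theta=\frac{2\lambda}{1-|b|^2}\;b\,e^{-i\Theta}.
  \end{equation}
  The same formula holds after applying an automorphism of the disk
  to both $G$ and~$b$.
\end{lemma}
\begin{proof}
  The quantity $U^2$ is an analytic function of~$\log p$, with leading term
  $-6\log p$.
  By~\eqref{eq:pF} and Lemma~\ref{le:p}, the function $\lambda^2=U^2/u^2$ is
  therefore smooth up to the boundary, where it equals $2\,\mathcal SF>0$.

  Let $\omega$ be the point of the upper half-plane corresponding to~$b$.
  By the definition of~$b$, at each interior point we have
  $\d_u\log\big((F-\omega)/(F-\bar\omega)\big)=-\lambda$,
  where $\omega$ is held fixed while differentiating.
  This says $F_\zeta=P(F)$ at that point, for the real quadratic polynomial
  $$
    P(Y):=\frac{\lambda\,(Y-\omega)(Y-\bar\omega)}{2\Im\omega}
         =A_2(Y-\Re F)^2+A_1(Y-\Re F)+A_0 .
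  $$
  Its discriminant is $-\lambda^2$. So its coefficients satisfy
  $$
    A_1=\frac{\Im F_\zeta}{\Im F},\qquad
    A_0=\Re F_\zeta+A_2(\Im F)^2,\qquad
    4A_0A_2=A_1^2+\lambda^2 .
  $$
  The quotient~$A_1$ is smooth up to the boundary, and $\Re F_\zeta>0$ nearby.
  Thus the resulting quadratic equation for~$A_2$ has a unique positive root,
  which is also smooth up to the boundary.
  The same then holds for~$P$ and for its root~$\omega$, with $\Im\omega>0$.

  Fix a boundary point and its polynomial~$P$.
  There we have $P(F)=F'$ and $P'(F)=F''/F'$.
  Solutions of $\tilde F'=P(\tilde F)$ have Schwarzian derivative $\lambda^2/2$,
  which equals~$\mathcal SF$ at our point.
  So the solution with the same initial value agrees with~$F$ to third order.
  In the disk it corresponds to a curve $\tilde G=e^{i\tilde\Theta}$ with
  $(\tilde G-b)/(1-\bar b\tilde G)=\text{const}\cdot e^{i\lambda t}$, for which
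  $$
    \frac{d\tilde\Theta}{dt}
     =\lambda\,\frac{1+|b|^2-2\Re(be^{-i\tilde\Theta})}{1-|b|^2}.
  $$
  Differentiating twice with respect to~$\tilde\Theta$ gives~\eqref{eq:caustic}.
  This argument applies equally to any other disk model.
\end{proof}

The next proposition resembles the index formula for hedgehogs~\cite{mm}.

\begin{proposition}\label{pr:wind}
  Let $K$ be a hole, with $\d K$ oriented as part of~$\d\Omega$.
  The closed curve $b(\d K)$ has nonpositive winding number
  about every point~$b_0$ not lying on it.
\end{proposition}
\begin{proof}
  We may assume $|b_0|<1$.
  Apply an automorphism of the disk taking $b_0$ to~$0$, and define
  $\Theta$ and~$k$ using the image of~$G$.
  Since $g$ maps $\d K$ diffeomorphically onto the unit circle,
  $\Theta$ increases by~$4\pi$ along~$\d K$.

  By~\eqref{eq:caustic}, the curve $k_{\Theta\Theta}-ik_\Theta$ avoids the origin.
  It meets the real axis exactly at the critical points of~$k$,
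  and each crossing is clockwise.
  If there are $j$ critical points, its winding number is~$-j/2$.
  So the winding number of~$b$ is $2-j/2$, and we must show $j\ge4$.

  This is a four-vertex theorem.
  Regarded as a form on the unit circle of values of~$g$,
  the form $d\Theta$ is invariant under $g\mapsto-g$.
  Hence $\int_{\d K}g\,d\Theta=0$.
  Since $\d K$ is closed, its normal integrates to zero:
  $$
    \int_{\d K}\frac gk\,d\Theta=\int_{\d K}g\,dt=0 .
  $$
  Let $c$ be the mean of~$1/k$ with respect to~$d\Theta$.
  Then $1/k-c$ is orthogonal to $1$, $\Re g$ and $\Im g$.
  It is not identically zero, by~\eqref{eq:caustic}.
  If it had at most two sign changes, some linear combination of these
  three functions would have the same sign pattern, a contradiction.
  So it changes sign at least four times, and $j\ge4$.
\end{proof}

\section{Rigidity}

\subsection{A Liouville theorem}

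Let $\beta$ be the one-form $\frac12\Im(\bar b\,db)$ on~$\overline\Omega$.
Then $d\beta=J\,dA$ is the pullback of the Euclidean area form of the disk,
and $J\ge0$ by Proposition~\ref{pr:db}.
By Proposition~\ref{pr:wind},
\begin{equation}\label{eq:sign}
  \int_{\d K}\beta\le0\qquad\text{for every hole }K,
\end{equation}
since this integral is the area integral of the winding number of $b(\d K)$.

The dilatation $1/\L$ of~$b$ is unbounded near~$\d\Omega$,
so we cannot estimate~$|\beta|$ by~$\sqrt J$.
But wherever this estimate fails, the foot point~$\xi$ moves slowly:

\begin{lemma}\label{le:key}
  There is a universal constant~$C$ such that $|d\xi|\,|\beta|\le C\sqrt J$
  almost everywhere. Where $p\le1/2$ we also have $|\beta|\le C\sqrt J$.
\end{lemma}
\begin{proof}
  We may assume $g\,g_z\ne0$ and $b\ne0$.
  Consider the hyperbolic triangle with vertices $0$, $G$ and~$b$.
  Its angle at~$G$ is~$\gamma$. Call its angle at~$b$~$\tau$;
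  this is also the angle between $E_1$ and the outward radial direction.

  Put $B:=|\alpha|(1-|b|^2)/(2\sinh U)$.
  Proposition~\ref{pr:db} gives $J=B^2\L$ and
  $|\beta|\le B(\sin\tau+\L)$. Therefore
  \begin{equation}\label{eq:beta}
    |\beta|\le\Big(1+\frac{\sin\tau}{\sqrt{\L}}\Big)\sqrt J .
  \end{equation}
  If $U\ge1$, as is the case when $p\le1/2$, then $\L\ge1/4$.
  Since $|d\xi|\le2$, both claims follow.

  Now let $U\le1$, so that $\L\ge U/4$ and $1-p\le U^2$.
  We may assume $\sin\tau>0$.
  The side opposite~$b$ has length $-\log\nu$, so the law of sines gives
  $$
    \sin\tau\le\frac{\sinh(-\log\nu)}{\sinh d}\le\frac{\sinh U}{2\nu}.
  $$
  The law of cosines for the angle at~$0$ gives
  $\sin\gamma\,\sin\tau\cosh d\le1+\cos\gamma\cos\tau$.
  As $\gamma+\tau\le\pi$, this is equivalent to
  $\tan(\gamma/2)\tan(\tau/2)\le e^{-d}$. Hence
  $$
    \gamma\,\tau\le4e^{-d}=4\tanh(U/2)\le2U .
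  $$
  Combining these bounds with Lemma~\ref{le:foot}, we get
  $$
    |d\xi|\sin\tau\le\sinh U+U^2+2U\le5U .
  $$
  Now \eqref{eq:beta} gives $|d\xi|\,|\beta|\le(2+10\sqrt U)\sqrt J$.
\end{proof}

\begin{theorem}\label{th:liouville}
  The functions $b$ and~$\lambda$ are constant.
\end{theorem}
\begin{proof}
  Fix a smooth function $\eta\colon[0,\infty)\to[0,1]$ equal to~$1$ on $[0,1]$
  and to~$0$ on $[2,\infty)$. For large~$R$ put
  $$
    \chi:=\eta(|\xi|/R)\,\eta(\ell/R).
  $$
  This function is constant on the boundary of each hole.
  By Proposition~\ref{pr:inf} it has compact support in~$\overline\Omega$.
  Its differential is supported in $T_R:=\{R\le r\le3R\}$,
  which has area at most~$CR^2$.

  The second factor contributes to~$d\chi$ only where $\ell\ge R\ge r/3$.
  There $p\le1/2$, again by Proposition~\ref{pr:inf}.
  So Lemmas~\ref{le:foot} and~\ref{le:key} give
  $|d\chi|\,|\beta|\le C\sqrt J/R$.

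  We apply Stokes' theorem to~$\chi^2\beta$.
  The boundary terms are nonpositive by~\eqref{eq:sign}, so
  $$
    \int_\Omega\chi^2J\,dA
     \le-2\int_\Omega\chi\,d\chi\wedge\beta
     \le\frac CR\int_{T_R}\chi\sqrt J\,dA
     \le C\Big(\int_{T_R}\chi^2J\,dA\Big)^{1/2},
  $$
  with constants independent of~$R$.
  This shows first that the left side is bounded, so that
  $\int_\Omega J\,dA<\infty$.
  But then the right side tends to zero as $R\to\infty$.
  Thus $J=0$, and Proposition~\ref{pr:db} shows that $db$ and~$d\lambda$
  vanish off a discrete set.
\end{proof}

\subsection{Proof of Main Theorem and Corollary}

\begin{proof}[Proof of the Main Theorem]
  Let $\Omega$ be an exceptional domain other than a half-plane.
  If it has at most two holes, Theorem~\ref{th:traizet} applies.
  Otherwise Proposition~\ref{pr:proper} and Theorem~\ref{th:liouville}
  show that $b$ and~$\lambda$ are constant.
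  After a rotation and a dilation, $b=a^2$ with $0\le a<1$,
  and $\lambda=2(1-a^4)$.

  The distance from $G$ to~$b$ satisfies $\tanh(d/2)=e^{-\lambda u}$.
  This is the second equation of~\eqref{eq:model},
  and differentiating it gives the first.
  Pick a point of~$\Omega$ where $g\ne\pm a$, and translate $\Omega_a$ so that
  its function~$g$ has the same value there.
  By~\eqref{eq:model}, the functions~$u$ of the two domains agree near this point.

  They then agree on the component~$V$ of $\Omega\cap\Omega_a$ containing it.
  At a boundary point of~$V$ one of them vanishes, and hence both do;
  so such a point lies in neither domain.
  Since both domains are connected, $\Omega=V=\Omega_a$.
\end{proof}

\begin{proof}[Proof of the Corollary]
  We recall Traizet's correspondence~\cite{tr}, to make clear that the direction
  we need requires no hypothesis at infinity.
  Let $M^+$ be the upper half of the bigraph, the graph of~$H$,
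  and put $W:=\sqrt{1+|\nabla H|^2}$, using Euclidean norms.
  The vector-valued one-form
  $$
    dx:=\frac1W\big(I+\nabla H\otimes\nabla H\big)\,dX
  $$
  is, up to a rotation, the horizontal part of the differential of the
  conjugate surface.
  It is closed and smooth up to~$\d M^+$.
  It vanishes along~$\d M^+$, where the conormal is vertical.
  So it has a primitive~$x$, which extends continuously to the $X$-plane
  as a constant on each hole.

  The derivative of~$x$ over the domain is symmetric, with eigenvalues
  $W$ and~$1/W$. Thus $x$ is the gradient of a convex function,
  and $z:=X+x$ is a homeomorphism of the plane.
  As a map on~$M^+$ it is conformal, with stretch factor $1+1/W$,
  which equals~$1$ on~$\d M^+$.
  So the height, regarded as a function~$u$ of~$z$, is positive and harmonic,
  with $u=0$ and $|\nabla u|=1$ on the boundary and $|\nabla u|<1$ inside.
  That is, $z(M^+)$ is an exceptional domain other than a half-plane.

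  The map~$x$ is its conjugate projection, so this domain determines
  $M^+=(z-x,u)$ up to translation.
  The exterior of the disk and the hairpin give catenoids with vertical and
  horizontal axis, and the domains~$\Omega_a$ with $a>0$ give
  Scherk's singly periodic surfaces~\cite{tr}.
  By the Main Theorem there are no other possibilities.
\end{proof}

\begin{thebibliography}{GKS}

\bibitem[BSS]{bss}
G.~R. Baker, P.~G. Saffman, J.~S. Sheffield,
\emph{Structure of a linear array of hollow vortices of finite cross-section},
J. Fluid Mech. \textbf{74} (1976), 469--476.

\bibitem[CR]{cr}
C.~Cos\'{\i}n, A.~Ros,
\emph{A Plateau problem at infinity for properly immersed minimal surfaces
with finite total curvature},
Indiana Univ. Math. J. \textbf{50} (2001), 847--879.

\bibitem[CY]{cy}
S.-Y. Cheng, S.-T. Yau,
\emph{Maximal space-like hypersurfaces in the Lorentz--Minkowski spaces},
Ann. of Math. \textbf{104} (1976), 407--419.

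\bibitem[EL]{el}
A.~Eremenko, E.~Lundberg,
\emph{Quasi-exceptional domains},
Pacific J. Math. \textbf{276} (2015), 167--183.

\bibitem[GKS]{gks}
K.~Gro{\ss}e-Brauckmann, R.~B. Kusner, J.~M. Sullivan,
\emph{Coplanar constant mean curvature surfaces},
Comm. Anal. Geom. \textbf{15} (2007), 985--1023.

\bibitem[GM]{gm}
J.~A. G\'alvez, P.~Mira,
\emph{Uniqueness of immersed spheres in three-manifolds},
J. Differential Geom. \textbf{116} (2020), 459--480.

\bibitem[HHP]{hhp}
L.~Hauswirth, F.~H\'elein, F.~Pacard,
\emph{On an overdetermined elliptic problem},
Pacific J. Math. \textbf{250} (2011), 319--334.

\bibitem[JK]{jk}
D.~Jerison, N.~Kamburov,
\emph{Structure of one-phase free boundaries in the plane},
Int. Math. Res. Not. (2016), 5922--5987.

\bibitem[KLT]{klt}
D.~Khavinson, E.~Lundberg, R.~Teodorescu,
\emph{An overdetermined problem in potential theory},
Pacific J. Math. \textbf{265} (2013), 85--111.

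\bibitem[Mar]{mm}
Y.~Martinez-Maure,
\emph{Indice d'un h\'erisson: \'etude et applications},
Publ. Mat. \textbf{44} (2000), 237--255.

\bibitem[MT]{mt}
L.~Mazet, M.~Traizet,
\emph{A quasi-periodic minimal surface},
Comment. Math. Helv. \textbf{83} (2008), 573--601.

\bibitem[MW]{mw}
W.~H. Meeks~III, M.~Wolf,
\emph{Minimal surfaces with the area growth of two planes:
the case of infinite symmetry},
J. Amer. Math. Soc. \textbf{20} (2007), 441--465.

\bibitem[Sc1]{sch}
R.~Schoen,
\emph{Uniqueness, symmetry, and embeddedness of minimal surfaces},
J. Differential Geom. \textbf{18} (1983), 791--809.

\bibitem[Sc2]{schramm}
O.~Schramm,
\emph{Transboundary extremal length},
J. Anal. Math. \textbf{66} (1995), 307--329.

\bibitem[Shi]{shi}
M.~Shiffman,
\emph{On surfaces of stationary area bounded by two circles,
or convex curves, in parallel planes},
Ann. of Math. \textbf{63} (1956), 77--90.

\bibitem[Tra]{tr}
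M.~Traizet,
\emph{Classification of the solutions to an overdetermined elliptic problem
in the plane},
Geom. Funct. Anal. \textbf{24} (2014), 690--720.

\end{thebibliography}

\end{document}
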